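\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ifin}{I_{\mathrm{fin}}}

\title{On isogenies of prime degree over real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over a real quadratic field $K$, with a $K$-rational isogeny of prime degree $p$. We prove that either $p\le 19$, or $p=37$, or the isogeny takes $E$ to a twist of its Galois conjugate. No assumption is made on $K$ or on the reduction of $E$, and the list of primes is optimal. Equivalently, for every prime $p\ge 23$ other than $37$, all non-cuspidal real quadratic points of $X_0(p)$ arise from rational points of $X_0^+(p)$.
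\end{abstract}

\section{Introduction}

Which primes occur as degrees of isogenies of elliptic curves over a given class of number fields? Over $\Q$, Mazur \cite{Mazur78} showed that they are the primes $p\le 19$ together with $37,43,67,163$. For real quadratic fields, where the question is important for Diophantine applications, there is the following result.

\begin{theorem*}[Michaud-Jacobs, {\cite[Theorem 1]{MJ}}]
Suppose that the real quadratic field $K$ has fundamental unit $\epsilon$ and class group of exponent at most $3$. If $E/K$ has a $K$-rational $p$-isogeny and is semistable above $p$, then $p\le 19$, or $p=37$, or $p$ ramifies in $K$, or $p$ splits in $K$ and divides $\mathrm{Norm}_{K/\Q}(\epsilon^{12}-1)$.
\end{theorem*}

Banwait and Derickx \cite{BD} have since bounded $p$, independently of the quadratic field, for several isogeny signatures. In particular their work removes the need for a condition on the class group. It does not bound $p$ for the signatures $(0,12)$, $(4,8)$ and $(6,6)$, and it needs the generalised Riemann hypothesis for $(0,6)$. So the last two alternatives of the theorem remain, and they allow primes that grow with $K$.

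Let $w$ be the Atkin--Lehner involution of $X_0(p)$, and let $X_0^+(p)=X_0(p)/w$. The quadratic points of $X_0(p)$ have been described for finitely many small $p$ \cite{BN,Box,NV,AKM}. For general $p$, assuming Brumer's conjecture, Parent \cite{Parent18} showed that those not arising from $X_0^+(p)(\Q)$ have height $O(p^5\log p)$. Bounds on isogeny degrees that rest on the Bombieri--Lang conjecture are studied in \cite{Turcas}. Our main result is unconditional, and covers every prime and every real quadratic field.

\begin{mainthm}\label{main}
Let $K$ be a real quadratic field with non-trivial automorphism $\tau$. Let $E/K$ be an elliptic curve with a $K$-rational subgroup $V_p$ of prime order $p$, and let $x\in X_0(p)(K)$ be the corresponding point. Then either
\begin{itemize}
\item $p\in\{2,3,5,7,11,13,17,19,37\}$; or
\item $x^\tau=w(x)$, and in particular $E/V_p\cong E^\tau$ over $\overline K$.
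\end{itemize}
\end{mainthm}

No prime can be removed from the list (Remark \ref{sharp}). Recall that $E$ is a \emph{$\Q$-curve} if it is isogenous to $E^\tau$ over $\overline K$.

\begin{maincor}\label{cor}
Let $E$ be an elliptic curve over a real quadratic field. If $E$ is not a $\Q$-curve, then its mod $p$ Galois representation is irreducible for all $p\ge 23$ with $p\neq 37$.
\end{maincor}

Theorem \ref{main} contains the theorem of Michaud-Jacobs. Indeed, if $p\ge 23$ is unramified, $E$ is semistable above $p$ and $x^\tau=w(x)$, then the isogeny signature is non-constant, so $p$ splits and divides $\mathrm{Norm}_{K/\Q}(\epsilon^{12}-1)$ by \cite[Lemma 3.4 and Corollary 4.2]{MJ}.

The second alternative of Theorem \ref{main} does occur, for instance with $p=103$ and $K=\Q(\sqrt{2885})$ \cite{AKM}. We do \emph{not} bound $p$ in that case. Such a bound is part of Elkies' conjecture \cite{Elkies} on the rational points of $X_0^+(p)$.

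The paper is organised as follows. In Section 2 we use \cite{BD} to restrict the reduction of $x$ at $p$. In Section 3 we study the toric reduction of the winding quotient by means of Hilbert class polynomials. This technique comes from work of Merel \cite{Merel01}, Parent \cite{Parent05} and Bilu, Parent and Rebolledo \cite{BPR}; see also \cite{Yap}. It settles all $p<48000$ and leaves one type of reduction for larger $p$. Section 4 exploits the real places of $K$. Section 5 gives an explicit form of Mumford's inequality \cite{Mumford} on $X_0(p)$. The idea of combining that inequality with the winding quotient is Parent's \cite{Parent18}. In Section 6 we apply it to whole Hecke orbits, with weights supplied by the functional equation, and this eliminates all $p>48000$.

\section{Isogeny signatures and reduction at $p$}

We keep the notation of Theorem \ref{main} and write
\[X=X_0(p),\qquad y=x^\tau,\qquad x'=wy.\]
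We must show that $x=x'$ when $p\ge23$ and $p\ne37$. For $p\le 89$ with $p\neq71$, this is contained in \cite[Lemma 5.1]{MJ}, which summarises the tables of \cite{BN,Box,NV}. \emph{From now on, $p=71$ or $p\ge97$.}

For a finite place $v$ of a number field, let $\mathcal X_v$ be the minimal resolution of the base change of the Deligne--Rapoport model of $X$ to the completed local ring at $v$. It is smooth if $v\nmid p$. Suppose that $v\mid p$ has ramification index $e$. Let $S$ be the set of supersingular $j$-invariants. Put $k_s=3$ for $s=0$, $k_s=2$ for $s=1728$, and $k_s=1$ otherwise, so that $\sum_{s\in S}1/k_s=(p-1)/12$. The special fibre is as follows (see \cite[Appendix]{Mazur77} or \cite[Section 2]{Parent18}). There are two lines $F_\infty$ and $F_0$, containing the cusps $\infty$ and $0$, with coordinates $j$ and $j\circ w$. For each $s\in S$, a chain of $ek_s-1$ lines joins the point $s$ of $F_\infty$ to the point $s^p$ of $F_0$.

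Put $\delta_v(z)=0$ or $1$ if the point $z$ reduces to $F_\infty$ or $F_0$ respectively, and $\delta_v(z)=i/(ek_s)$ if it reduces to the $i$th line of the chain at $s$. Then $\delta_v(wz)=1-\delta_v(z)$. The modular unit
\[u(\xi)=\Delta(\xi)/\Delta(p\xi),\qquad u\circ w=p^{12}/u,\]
is invertible at the generic point of $F_\infty$. If $j(z)$ is integral at $v$, then
\begin{equation}\label{unit}
|u(z)|_v=1\quad(v\nmid p),\qquad |u(z)|_v=p^{-12\delta_v(z)}\quad(v\mid p).
\end{equation}
All absolute values extend the usual ones on $\Q$. We fix a prime $\fp_0\mid p$ of $K$ and write $\delta=\delta_{\fp_0}$.

\begin{lemma}\label{trace}
We have $\delta(x)+\delta(y)\in\{\frac12,1,\frac32\}$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the character giving the Galois action on $V_p$, and let $\fp\mid p$ have ramification index $e$ and residue degree $f_\fp$. On inertia at $\fp$, the character $\lambda^{12}$ is the $a_\fp$th power of the fundamental character of level one, where $0\le a_\fp\le12e$. The trace of the isogeny signature is $\sum_\fp f_\fp a_\fp$. By \cite[Theorem 1.4 and Table 1]{BD}, if this trace is not $6$, $12$ or $18$, then $p\le53$ or $p=73$. It therefore suffices to show that $a_\fp=12e(1-\delta_\fp(x))$.

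If $\delta_\fp(x)=0$ or $1$, then $\lambda^{12}$ agrees on inertia with the twelfth power of the cyclotomic character or with the trivial character respectively, and the formula holds. Otherwise a quadratic twist of $E$ acquires good reduction over a totally ramified extension of degree $e'\in\{1,3,4\}$. By \eqref{unit}, the isogeny acts on N\'eron differentials through an element of valuation $r=ee'(1-\delta_\fp(x))$. Inertia over the extension then acts on $V_p$ through the $r$th power of its fundamental character \cite{Raynaud}. Hence $p-1$ divides $e'(a_\fp-12e(1-\delta_\fp(x)))$. The second factor is an integer of absolute value at most $23$, so it is zero.
\end{proof}

\section{Eliminating primes}

\subsection{The winding quotient}

Let $J$ be the Jacobian of $X$ and $\T$ its Hecke algebra. Let $I_e\subset\T$ be the annihilator of the newforms $f$ with $L(f,1)\ne0$, and let $\pi:J\to A=J/I_eJ$ be the winding quotient. Then $w=-1$ on $A$, and $A(\Q)$ is finite \cite{KL,Merel96}.

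In characteristic $p$, the identity component of the N\'eron model of $J$ is a torus whose character group is $\Z[S]^0$, the first homology of the dual graph. Consider a divisor on the smooth locus of the special fibre, of degree zero on each component. The value on it of a Frobenius-invariant character $m=\sum m_s[s]$ is found by evaluating
\begin{equation}\label{char}
f_m(j)=\prod_s(j-s)^{m_s}\ \text{ on }F_\infty,\qquad f_m(j\circ w)^{-1}\ \text{ on }F_0,\qquad \zeta^{m_s}\ \text{ on }G,
\end{equation}
and multiplying. Here $G$ runs over the lines of the chains, $s$ is the index of the chain, and $\zeta$ is a suitably oriented coordinate on $G$ with its zero and pole at the nodes.

Let $H_d$ be the Hilbert class polynomial of the order of discriminant $-d$, and $h_d$ its degree. We call $d$ \emph{inert} if $\left(\frac{-d}{p}\right)=-1$. In that case let $e_d\in\Z[S]$ be the divisor of zeros of $H_d$ modulo $p$. We use three known results.

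\begin{itemize}
\item[(E)] (Emerton \cite[Theorem 4.13]{Emerton}.) The group $A(\Q)$ injects into the component group of $A$ at $p$. The map on component groups induced by $\pi$ is onto; equivalently, the torus of $A$ has as character group the whole of $M=\Z[S]^0[I_e]$.
\item[(G)] (Gross \cite{Gross87}; see also \cite{Parent05}.) Every integral combination of the $e_d$ of degree zero lies in $M$. For fundamental discriminants this holds because the squared length of the $f$-component of $e_d$ is a multiple of $L(f,1)$. The general case follows on applying Hecke operators.
\item[(K)] (Kaneko \cite[Theorems 1, 2 and 2$'$]{Kaneko}.) Every $s\in S\cap\F_p$ occurs in some $e_d$ with $d\le4\sqrt{p/3}$. If $d<p$ then $e_d$ has no multiple points. If $d\ne d'$, then $e_d$ and $e_{d'}$ are disjoint when $dd'<4p$, and also when $dd'$ is a square less than $p^2$.
\end{itemize}

Since $A$ is semistable, (E) shows that a point of $A(\Q)$ which reduces to the identity component over $K_{\fp_0}$ is zero.

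\begin{lemma}\label{crit}
Suppose that $\delta(x)+\delta(y)=1$. Then $x$ and $x'$ reduce to the same component $F$, and $\pi(x-x')=0$. If the functions \eqref{char}, for $m\in M$, separate points and tangent vectors on the smooth locus of $F$, then $x=x'$.
\end{lemma}

\begin{proof}
We have $\delta(x)=\delta(x')$. If $p$ is unramified in $K$, then $\delta$ determines the component. If $p$ is ramified, then $\delta(x)=\frac12$ and $j(x),j(y),j(x')$ reduce to the same element of $\F_p$. This proves the first claim. The point $\pi(x-x')=\pi(x+y-0-\infty)$ is rational and lies on the identity component, so it is zero. Under the last hypothesis, $x$ and $x'$ therefore have the same reduction, and $z\mapsto\pi(z-x')$ is a formal immersion there. As in \cite{Mazur78}, this forces $x=x'$.
\end{proof}

The class polynomials that we need are the following. The linear ones have the roots
\[
\begin{array}{c|ccccccc}
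d&3&12&4&16&7&28&8\\\hline
j&0&54000&1728&287496&-3375&255^3&8000
\end{array}
\]
\[
\begin{array}{c|ccccc}
d&11&19&43&67&163\\\hline
j&-32^3&-96^3&-960^3&-5280^3&-640320^3
\end{array}
\]
and the quadratic ones are $H_d=j^2+a_dj+b_d$, where
\[
\begin{array}{c|rr}
d&a_d&b_d\\\hline
15&191025&-121287375\\
20&-1264000&-681472000\\
24&-4834944&14670139392\\
32&-52250000&12167000000\\
35&117964800&-134217728000\\
36&-153542016&-1790957481984\\
51&5541101568&6262062317568\\
52&-6896880000&-567663552000000\\
64&-82226316240&-7367066619912\\
88&-6294842640000&15798135578688000000\\
91&10359073013760&-3845689020776448\\
100&-44031499226496&-292143758886942437376\\
115&427864611225600&130231327260672000
\end{array}
\]

\subsection{Supersingular reduction}

\begin{proposition}\label{ss}
If $\delta(x)+\delta(y)=1$ and $0<\delta(x)<1$, then $x=x'$.
\end{proposition}

\begin{proof}
The point $x$ reduces to the chain at some $s\in\F_p$. By Lemma \ref{crit} it suffices to find $m\in M$ with $m_s=1$. Suppose instead that a prime $\ell$ divides $m_s$ for all $m\in M$. By (K), $s$ occurs exactly once in some $e_d$ with $d\le4\sqrt{p/3}$. Note that $p/d>3$ and $p/d\ge3d/16$.

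If $d\le4$, then $e_d-e_{4d}$ gives a contradiction. If $-d$ is not fundamental and $-d_0$ is the associated fundamental discriminant, then so does $e_d-(h_d/h_{d_0})e_{d_0}$. So $-d<-4$ is fundamental; let $\chi$ be its character. The elements $(q-\chi(q))e_d-e_{q^2d}$ show that
\[\chi(q)\equiv q\pmod\ell\qquad\text{for all primes }q<p/d.\]
Taking $q=2$ leaves two cases.

Suppose that $\chi(2)=-1$ and $\ell=3$. Then $\chi(3)=0$, so $d=3k$ with $k\equiv1\pmod 8$ squarefree and $k>1$. The non-trivial even character $\left(\frac{k}{\cdot}\right)$ equals $1$ on all positive integers below $k/2$ that are prime to $3$. Evaluating it at $(k-3)/2$ shows that it also equals $1$ at $3$. So it is trivial, a contradiction.

Suppose that $\chi(2)=0$ and $\ell=2$. For any inert prime $q\equiv3\pmod4$, the class number $h_q$ is odd. The element $h_qe_d-h_de_q$ shows that $h_d$ is odd and that $s$ occurs in $e_q$. By genus theory $d=8$, and then $q>p/2$ by (K). If $p\equiv7\pmod 8$, then $e_8-e_4$ gives a contradiction. Otherwise $p\equiv5\pmod8$, and $h_{4p}>2$ because $p>37$ \cite{Stark}. The non-principal genus of discriminant $-4p$ therefore contains a reduced form $(a,b,c)$ with $3\le a\le c\le p/a+a/4<p/2$. One of $a,c$ is $3$ modulo $4$, and so has a prime factor $q\equiv3\pmod 4$. As $-p$ is a square modulo $q$, this $q$ is inert. But $q<p/2$, a contradiction.
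\end{proof}

\begin{proposition}\label{six}
We have $\delta(x)+\delta(y)=1$.
\end{proposition}

\begin{proof}
Suppose not. Applying $w$ and $\tau$ if necessary, Lemma \ref{trace} leaves two possibilities. Either $p$ splits and $(\delta(x),\delta(y))=(0,\frac12)$, or $p$ ramifies and $\delta(x)=\delta(y)=\frac14$. In both cases $y$ reduces to the chain at $1728$, so $p\equiv3\pmod4$. Consider the rational divisor
\[P=(x-wx)+(y-wy)-(\infty-0).\]
In the split case it has degree zero on each component. In the ramified case the same is true of $P+G_1-G_3$, where $G_1,G_2,G_3$ are the lines of the chain. Hence $\pi(P)=0$.

Let $a$ be the reduction of $j(x)$. A character $m\in M$ with $m_{1728}=0$ depends only on the restriction of a line bundle to the components outside this chain. So \eqref{char} gives $f_m(a)^2=1$ in both cases. If $a\ne\infty$, it follows that
\[H_d(a)=\pm H_{16}(a)^2\qquad(d=36,64,100).\]
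With $a=287496+5586\beta$, these equations become
\begin{align*}
12(1141\beta+61226)&=\varepsilon_1\beta^2,\\
729(10096\beta+519777)&=\varepsilon_2\beta^2,\\
1810836(41353\beta+51246162)&=19\varepsilon_3\beta^2,
\end{align*}
where $\varepsilon_i\in\{0,1\}$. In each of the eight cases, the first equation, the second, or their difference is linear. Substituting its solution in the other two equations gives two integers divisible by $p$. By Euclid's algorithm, their common prime factors are at most $43$ in every case. So $a=\infty$, and $p$ splits.

The character $e_4-e_{16}$ now shows that $y$ and $wy$ have the same reduction. The map
\[(z_1,z_2)\mapsto\pi\bigl(2(z_1-\infty)+(z_2-wy)\bigr)\]
vanishes at $(x,y)$ and at $(\infty,wy)$, and these pairs have the same reduction. The coefficients of $1/j$ in $H_{36}/H_{16}^2$ and $H_{64}/H_{16}^2$ are $-2^43^27^3\cdot19\cdot163$ and $-2^63^77^2\cdot19\cdot631$. One of them is non-zero modulo $p$. Together with $e_4-e_{16}$, this shows that the map is a formal immersion at the common reduction. Hence $x=\infty$, which is absurd.
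\end{proof}

\subsection{Ordinary or multiplicative reduction}

\begin{proposition}\label{ord}
Suppose that $\{\delta(x),\delta(y)\}=\{0,1\}$. If $p\not\equiv1\pmod{12}$ or $p<48000$, then $x=x'$.
\end{proposition}

\begin{proof}
By Lemma \ref{crit} and (G), it is enough to find either two inert $d$ for which the $H_d$ are linear and distinct modulo $p$, or three inert $d$ for which the quadratics $H_d^{2/h_d}$ are linearly independent modulo $p$. In both cases the ratios embed the $j$-line. Write $\det(d_0,d_1,d_2)$ for the determinant whose rows are the coefficients of the three quadratics, in decreasing order of degree.

If $3$, $4$ or $7$ is inert, we use the pair $(3,12)$, $(4,16)$ or $(7,28)$. Otherwise $p\equiv1\pmod{12}$ and $p$ is a square modulo $7$. If $p$ is not a square modulo $5$, or if $p\equiv5\pmod8$, we use respectively
\begin{align*}
\det(15,20,35)&=2^7\cdot5^5\cdot7\cdot11^2\cdot13\cdot19\cdot37^2\cdot43\cdot53,\\
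\det(8,24,32)&=2^{17}\cdot3\cdot5^3\cdot7^2\cdot13^3\cdot37\cdot59\cdot61.
\end{align*}
There remain the primes $p\equiv1,121,169,289,361,529\pmod{840}$. Running through these six progressions up to $48000$, one finds that for all but twelve primes there are distinct inert $d,d'\in\{11,19,43,67,163\}$ with $dd'<4p$. Such a pair suffices, by (K). The twelve primes are treated in Table \ref{tab}.
\end{proof}

\begin{table}[ht]
\[
\begin{array}{|r|c|r||r|c|r|}\hline
p&d_0,d_1,d_2&\det\bmod p&p&d_0,d_1,d_2&\det\bmod p\\\hline
1201&11,52,91&626&21961&67,51,115&15454\\
2689&19,52,91&1893&26161&67,52,91&3189\\
9241&43,52,91&8815&31081&11,52,91&18163\\
12049&19,52,91&9022&35281&163,51,115&20907\\
16921&43,52,91&13926&38329&67,52,91&11957\\
20521&11,52,91&4505&41161&11,88,115&13718\\\hline
\end{array}
\]
\caption{\label{tab}Inert discriminants for the twelve remaining primes.}
\end{table}

From now on we suppose, for a contradiction, that $x\ne x'$. By the results of this section,
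\begin{equation}\label{hyp}
p>48000,\quad p\equiv1\ (\mathrm{mod}\ 12),\quad p\text{ splits in }K,\quad\{\delta(x),\delta(y)\}=\{0,1\}.
\end{equation}

\section{Real points}

Fix a real embedding of $K$. A non-cuspidal point $z\in X(K)$ is represented by $(\mathbb C/\Lambda,V)$, with $\Lambda$ and $V$ stable under complex conjugation. After scaling by a real or purely imaginary number, we have $\Lambda=\Z+\Z\xi$ and $V=\langle1/p\rangle$, where
\[\xi=it\quad(\text{type }+)\qquad\text{or}\qquad\xi=(1+it)/2\quad(\text{type }-).\]
Here $t=t(z)>0$ is the ratio of the covolumes of $\Lambda\cap i\R$ and $\Lambda\cap\R$. The involution $w$ preserves the type and sends $t$ to $1/(pt)$. Let $U_\pm(t)=\log|u(\xi)/p^6|$, so that $U_\pm(1/(pt))=-U_\pm(t)$.

\begin{lemma}\label{mono}
The functions $U_\pm$ are strictly increasing. If $U_+(t)=U_-(t')$, then $\frac12<t'/t<2$, and $t'=t$ only if $t=1/\sqrt p$.
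\end{lemma}

\begin{proof}
The derivative of $U_\pm$ is a positive multiple of $pE_2(p\xi)-E_2(\xi)$. This series has positive Fourier coefficients, which deals with $U_+$. For $U_-$ we may assume that $t\ge1/\sqrt p$. Put $P(t)=E_2((1+it)/2)$. For $t\ge1$ the Fourier expansion gives $1\le P(t)\le3$. For $t\le1$ the transformation law gives
\[P(t)=\frac{12}{\pi t}-\frac{P(1/t)}{t^2}\le\frac{36}{\pi^2}.\]
So $pP(pt)-P(t)>0$.

We have $u=q^{1-p}\prod_{p\nmid n}(1-q^n)^{24}$. Replacing $q>0$ by $-q$ increases $|u|$, so $U_+(t)<U_-(2t)$. Applying $w$ gives $U_-(t/2)<U_+(t)$. Finally,
\[U_+(t)-U_-(t)=\log\frac{\phi(pt)}{\phi(t)},\qquad \phi(t)=\left|\frac{\Delta((1+it)/2)}{\Delta(it)}\right|=\frac{16}{\kappa(t)(1-\kappa(t))},\]
where $\kappa(t)$ is Legendre's modular function at $it$. It is strictly decreasing, with $\kappa(1/t)=1-\kappa(t)$. Hence $\phi(pt)=\phi(t)$ only if $pt=1/t$.
\end{proof}

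\begin{corollary}\label{integral}
If $j(x)$ is an algebraic integer, then $x$ and $x'$ have opposite types and $t(x')/t(x)\notin\Z$.
\end{corollary}

\begin{proof}
By \eqref{unit} and \eqref{hyp}, the rational number $u(x)/u(x')=u(x)u(y)/p^{12}$ is a unit. So $|u(x)|=|u(x')|$. Now apply Lemma \ref{mono}, noting that $x\ne x'$ and, by \eqref{hyp}, that $x\ne wx$.
\end{proof}

For a cyclic subgroup $G\subset E$ of order prime to $p$, let $x_G$ be the point $(E/G,(V_p+G)/G)$. For $p\nmid n$, let $C_n$ be the correspondence with $C_nx=\sum_{|G|=n}x_G$. We write $\psi(n)$ for its degree.

\begin{proposition}\label{distinct}
The curve $E$ does not have complex multiplication. The points occurring in $C_nx$, $wC_nx$, $C_ny$ and $wC_ny$, for all $n$ prime to $p$, are pairwise distinct.
\end{proposition}

\begin{proof}
Suppose that $E$ has complex multiplication. The endomorphism rings of $E$ and $E/V_p$ have class number at most $2$. So their conductors are prime to $p$, the rings coincide, and $V_p=E[\mathfrak a]$ for an ideal $\mathfrak a$ of norm $p$. Since $K$ is real, $\mathfrak a=\overline{\mathfrak a}$. Then $E$ is potentially supersingular above $p$, contrary to \eqref{hyp}.

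It follows that the points $x_G$ and $wx_G$ are pairwise distinct, and it remains to show that $y$ is not among them. Isogenies of degree prime to $p$ preserve $\delta$, so $y\ne x_G$. Suppose that $y=wx_G$, that is, $x'=x_G$. Then $G$ is non-trivial and $K$-rational.

We claim that $j(x)$ is integral. If not, $x$ and $x_G$ reduce to the same cusp modulo a prime of some characteristic $q$. Applying $w$, we may take this cusp to be $\infty$. The annihilator of $I_e$ is a non-zero saturated ideal, so it contains some $T\notin q\T$. The cotangent space of the N\'eron model of $J$ is $S_2(\Gamma_0(p),\Z)$, which is dual to $\T$ \cite[II.9]{Mazur77}. So it contains a form $f$ with $q\nmid a_1(Tf)$, and $z\mapsto T(z-\infty)$ is a formal immersion at $\infty$ in characteristic $q$. Since $T$ factors through $\pi$ and $\pi(x-x')=0$, we get $x=x'$. This proves the claim.

Write $G=H\times H'$ with $H$ and $H'$ of coprime orders. The involution $z\mapsto z'=w(z^\tau)$ exchanges $x$ and $x_G$ and respects the correspondences $C_n$, so $(x_H)'=x_{H'}\ne x_H$. Thus Corollary \ref{integral} applies to $x_H$. Lattices are determined locally, so there are numbers $\rho_\ell\in\ell^{\Z}$, one for each prime $\ell$ dividing $|G|$, such that
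\[t(x_H)=t(x)\prod_{\ell\text{ dividing }|H|}\rho_\ell\]
for all such $H$. Let $H$ be the product of the Sylow subgroups with $\rho_\ell<1$. Then $t(x_{H'})/t(x_H)=\prod_\ell\max(\rho_\ell,\rho_\ell^{-1})$ is an integer, a contradiction.
\end{proof}

For a non-cuspidal point $z$ over a number field $L$, put $n_v=[L_v:\Q_v]/[L:\Q]$ and
\[\hh(z)=\sum_vn_v\hh_v(z),\qquad \hh_v(z)=\begin{cases}\log^+|j(z)|_v&v\text{ finite},\\-\log\bigl(|\Delta(\xi)|(\operatorname{Im}\xi)^6\bigr)&v\text{ infinite},\end{cases}\]
where $\xi$ represents $z$ at $v$. Up to an additive constant, $\hh$ is twelve times the stable Faltings height. An isogeny of degree $n$ therefore changes it by at most $6\log n$ \cite{Faltings}. If $Y=\operatorname{Im}\xi\ge\sqrt3/2$, the product formula for $\Delta$ gives
\begin{equation}\label{hY}
\hh_v(z)\ge2\pi Y-6\log Y-0.11\ge4Y.
\end{equation}

\begin{lemma}\label{large}
We have $\hh(x)+\hh(wx)\ge9\sqrt p$.
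\end{lemma}

\begin{proof}
All local terms are non-negative. A prime at which $j(x)$ is not integral contributes at least $\frac12(p+1)\log2$, which is enough. So assume that $j(x)$ is integral. By Corollary \ref{integral}, $x$ has type $+$ at one real place and type $-$ at the other.

Put $c_+=2\pi$ and $c_-=\pi$. As a function of $t$, the local height of a point of type $\pm$ is invariant under $t\mapsto1/t$, and is at least $c_\pm t-6\log t$ for $t\ge1$. By symmetry we may assume that $t\ge1/\sqrt p$. If $t\le1$, then
\[\hh_v(x)+\hh_v(wx)\ge c_\pm(1/t+pt)-6\log p\ge2c_\pm\sqrt p-6\log p.\]
If $t\ge1$, then $\hh_v(wx)$ alone exceeds this bound. Averaging over the two places gives $3\pi\sqrt p-6\log p\ge9\sqrt p$.
\end{proof}

\section{The height pairing}

Write $\langle z,z'\rangle$ for the absolute N\'eron--Tate pairing of the classes of $z-\infty$ and $z'-\infty$ in $J(\overline\Q)\otimes\R$, where in this section $z$ and $z'$ are independent points. As $0-\infty$ is torsion, passing to these classes commutes with $w$ and the $C_n$, and these operators are self-adjoint. Call a non-cuspidal point $z$ \emph{admissible} if $\delta_v(z)\in\{0,1\}$ for all $v\mid p$. Let $\cE_2$ and $\cE_3$ be the sums of the two elliptic points of order $2$ and of order $3$. By \eqref{hyp}, the points $x$ and $y$, the elliptic points, and all their translates under $w$ and the $C_n$ are admissible.

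\subsection{Local terms}

At a finite place, let $g_v(z,z')\ge0$ be the intersection number of distinct points on $\mathcal X_v$, multiplied by $-\log|\varpi|_v$ for a uniformiser $\varpi$.

At an infinite place we use the hyperbolic Green function, which we estimate through a spectral gap, in the spirit of \cite{JK,Bruin}. Let $\rho$ denote hyperbolic distance and $k_t(\rho)>0$ the heat kernel of the upper half-plane. It satisfies
\begin{equation}\label{heat}
k_t(\rho)\le\frac{e^{-\rho^2/4t}}{4\pi t},\qquad2\pi\int_0^\infty k_t(\rho)\,dt=-\log\tanh\frac\rho2.
\end{equation}
With $\mathcal V=\pi(p+1)/3$, put
\[K_t(z,z')=\sum_{\gamma\in\Gamma_0(p)/\pm1}k_t(\rho(\xi,\gamma\xi')),\qquad g_v(z,z')=2\pi\int_0^\infty\Bigl(K_t(z,z')-\frac1{\mathcal V}\Bigr)dt.\]
By \cite{KS}, the non-zero spectrum of the Laplacian is at least $\mu=975/4096$. The semigroup property and Cauchy--Schwarz then give, for $t\ge\frac14$,
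\begin{equation}\label{gap}
|K_t(z,z')-1/\mathcal V|\le e^{-\mu(t-1/4)}\sqrt{K_{1/4}(z,z)K_{1/4}(z',z')}.
\end{equation}

\begin{lemma}\label{green}
Let $v$ be an infinite place.
\begin{enumerate}
\item[(i)] For $z\ne z'$ we have
\[(p+1)g_v(z,z')\ge-26\log p-139-0.02(\hh_v(z)+\hh_v(z')).\]
\item[(ii)] If $z$ or $wz$ is represented by $\xi$ with $Y=\operatorname{Im}\xi\ge1/(2\sqrt p)$, then
\[g_v^{\mathrm{reg}}(z):=\lim_{z'\to z}\Bigl(g_v(z,z')+\log\tanh\frac{\rho(z,z')}2\Bigr)\le8.5+26Y.\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\pi k_{1/4}(\rho)\le e^{-\rho^2}\le\cosh^{-2}\rho$. To sum over $\Gamma_0(N)/\pm1$ we use
\[\cosh\rho(\xi,\xi')=\frac{(\operatorname{Re}(\xi-\xi'))^2+Y^2+Y'^2}{2YY'},\qquad\sum_{b\in\Z}\frac1{((b+a)^2+R^2)^2}\le\frac1{R^4}+\frac\pi{2R^3}.\]
The translations contribute at most $1+2.23Y$ to $\sum_\gamma\cosh^{-2}\rho(\xi,\gamma\xi)$. For the other elements, sum first over left translates and then over bottom rows. They contribute at most
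\begin{equation}\label{rest}
4\Bigl(\frac1{Y^2}+\frac\pi{2Y}\Bigr)\Bigl(\frac{\zeta(4)}{N^4Y^2}+\frac{\pi\zeta(3)}{2N^3Y}\Bigr).
\end{equation}

(i) Bound $K_{1/4}$ by the sum of level one, and move $\xi$ so that $Y\ge\sqrt3/2$. Then \eqref{rest} is less than $46$, so by \eqref{hY}
\[K_{1/4}(z,z)\le15+Y\le B(z):=15+\hh_v(z)/4.\]
Use $K_t\ge0$ for $t\le\frac14+\mu^{-1}\log(\mathcal V\sqrt{B(z)B(z')})$, and \eqref{gap} for larger $t$. This gives
\[(p+1)g_v(z,z')\ge-\frac32-\frac6\mu\Bigl(1+\log\mathcal V+\frac12\log B(z)B(z')\Bigr).\]
Now $6/\mu<25.21$ and $\log\mathcal V<\log p+0.047$. Also $\log B\le\log200-1+B/200\le4.374+\hh_v/800$. Part (i) follows.

(ii) As $w$ is an isometry, we may assume that $\xi$ represents $z$. For $N=p$ the quantity \eqref{rest} is less than $10^{-5}$. By \eqref{gap}, the range $t\ge\frac14$ contributes at most $(2/\mu)(1+2.23Y+10^{-5})\le8.41+19Y$. In the range $t\le\frac14$ we use \eqref{heat}. The identity contributes at most $-\log\tanh(\rho/2)$. The other translations contribute at most
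\[\sum_{b\ge1}\log(1+4Y^2/b^2)\le2\pi Y.\]
Each remaining element has $\rho\ge1$ and contributes at most $e^{-\rho^2}$, for a total below $10^{-5}$.
\end{proof}

Extend $g_v$ bilinearly, put $I=\sum_vn_vg_v$, and let $\Ifin$ be the sum over finite places. If $j(z)\ne0,1728$, we also define
\[g_v(z,z)=\lim_{z'\to z}\bigl(g_v(z,z')+\log|j(z')-j(z)|_v\bigr).\]

\begin{lemma}\label{formula}
There is an absolute constant $c\in(-1,0)$ with the following property. For admissible points $z,z'$, which are distinct or have $j$-invariant different from $0,1728$,
\begin{multline*}
\langle z,z'\rangle=-I(z,z')+\frac{\hh(z)+\hh(z')+c}{p+1}\\
-\frac{12\log p}{p-1}\sum_{v\mid p}n_v\Bigl(\delta_v(z)-\frac p{p+1}\Bigr)\Bigl(\delta_v(z')-\frac p{p+1}\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
We use N\'eron's decomposition into local symbols \cite{Gross86}, taking $j-j(z)$ as local parameter at a common point $z$ of the supports. Let $D,D'$ be divisors of degree zero supported on admissible points. At a finite place $v\nmid p$ the local symbol is $-g_v(D,D')$. The same holds at an infinite place. Indeed $g_v(D,\cdot)$ is harmonic away from $D$ and has the correct singularities, and it extends across the cusps because it is $O(\sqrt Y)$ there, by \eqref{gap}. At $v\mid p$, the resistance between $F_0$ and $F_\infty$ in the dual graph is $12e/(p-1)$. So the local symbol is
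\[-g_v(D,D')-\frac{12\log p}{p-1}\delta_v(D)\delta_v(D').\]

Take $D=z-j^*(a)/(p+1)$ and $D'=z'-j^*(b)/(p+1)$. Here $a\ne b$ are rational numbers, not integral at $p$, and different from $j(z)$ and $j(z')$. The fibres $j^*(a)$ and $j^*(b)$ are linearly equivalent to a cuspidal divisor, and have degree $p$ on $F_0$. For every $v$,
\[g_v(z,j^*(b))=-\log|j(z)-b|_v+\hh_v(z)+\hh_v(b)+c_v.\]
At finite places this is the projection formula, with $c_v=0$. At infinite places the left side unfolds to the Green function of level one. The identity is then \cite[Proposition 5.1]{GZ} combined with Kronecker's limit formula, with
\[c_v=c=6\bigl(2\gamma_{\mathrm{Euler}}-1-2\log2-2\zeta'(2)/\zeta(2)\bigr)=-0.55\ldots.\]
By the product formula, $I(z,j^*(b))=\hh(z)+\hh(b)+c$. Expanding $I(D,D')$ gives the result.
\end{proof}

\subsection{Two inequalities}

\begin{proposition}\label{mumford}
For distinct admissible points $z,z'$,
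\[\langle z,z'\rangle\le\langle z,z'\rangle+\Ifin(z,z')\le\frac{1.02(\hh(z)+\hh(z'))+26\log p+140}p.\]
\end{proposition}

\begin{proof}
Each product in the last term of Lemma \ref{formula} is at least $-p/(p+1)^2$, so that term is at most $1/(p+1)$. Now apply Lemma \ref{green}(i).
\end{proof}

\begin{proposition}\label{self}
We have
\[\langle x,x\rangle\ge\frac{\hh(x)}6-11.1-\frac7p(\hh(x)+\hh(wx))-\frac12\Ifin(x,\cE_2)-\frac23\Ifin(x,\cE_3).\]
\end{proposition}

\begin{proof}
By Lemma \ref{formula} and the product formula, $\langle x,x\rangle\ge-\sum_vn_vr_v-0.01$, where
\[r_v=g_v(x,x)-\tfrac16\log|j(x)^4(j(x)-1728)^3|_v.\]
Consider
\[\eta=\frac{(dj)^{\otimes6}}{j^4(j-1728)^3}=\Delta(\xi)(2\pi i\,d\xi)^{\otimes6}.\]
Its divisor on $X$ is $j^*(\infty)-6(0)-6(\infty)-3\cE_2-4\cE_3$. At a finite place, $x$ meets a component on which $j$ is non-constant, so $\eta$ has no pole along that component. Writing $\eta$ in terms of a local equation of the section $x$ gives
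\[r_v\le-\tfrac16\hh_v(x)+g_v\bigl(x,(0)+(\infty)+\tfrac12\cE_2+\tfrac23\cE_3\bigr).\]
Since $j$ has a pole of order $p$ at the cusp $0$, we have $p\,g_v(x,0)\le\hh_v(x)$. Similarly $p\,g_v(x,\infty)\le\hh_v(wx)$.

At an infinite place, $r_v=-\frac16\hh_v(x)+\log4\pi+g_v^{\mathrm{reg}}(x)$. Because $K$ is real, Lemma \ref{green}(ii) applies. By \eqref{hY} applied to $p\xi$, we have $4pY\le\hh_v(x)+\hh_v(wx)$. Summing over $v$ proves the proposition.
\end{proof}

\section{Computations}

Replacing $x$ by $wx$ if necessary, we assume that $\hh:=\hh(x)\ge\hh(wx)$. By Lemma \ref{large} and \eqref{hyp},
\[\hh\ge4.5\sqrt p>985,\qquad\log p\le0.011\,\hh.\]
We will obtain incompatible bounds for $\langle x,x\rangle$, in three steps.

For a formal sum $D=\sum_{p\nmid n}(d_nC_n+d'_nwC_n)$ with non-negative coefficients, put
\[\|D\|=\frac1p\sum_n(d_n+d'_n)\psi(n)e^{n/p}.\]
Let $z\in\{x,y\}$, and let $z'\ne z$ occur in $C_nz_0$ or $wC_nz_0$. We use Proposition \ref{mumford}, the inequality $\log n\le\log p+n/p$, and the fact that elliptic points have height less than $7$. They give
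\begin{equation}\label{pair}
\langle z,z'\rangle\le\frac{\hh\,e^{n/p}}p\cdot\begin{cases}2.54&\text{if }z_0\in\{x,y\},\\1.53&\text{if }z_0\text{ is elliptic}.\end{cases}
\end{equation}

\medskip
\textbf{Step 1: two relations.} Put $\alpha=1/20$ and $\alpha'=4\pi^2/(p\alpha)=80\pi^2/p$. In $\T\otimes\R$ define
\[\Theta=\sum_{N\ge1}\Bigl(e^{-\alpha N}+\frac{\alpha'}\alpha e^{-\alpha'N}w\Bigr)T_N,\qquad \mathcal L=\sum_{N\ge1}\frac{e^{-\alpha N}-e^{-\alpha'N}w}N\,T_N.\]
A newform $f$ with $w$-eigenvalue $w_f$ satisfies $f(i/(pY))=-w_fpY^2f(iY)$. Taking $Y=\alpha/2\pi$ shows that $\Theta f=0$. Splitting the integral $L(f,1)=2\pi\int_0^\infty f(iY)\,dY$ at the same point shows that $\mathcal Lf=L(f,1)f$. Let $Z=x+y$, which is a rational divisor. As $A(\Q)$ is finite, we obtain
\[\Theta=0,\qquad\langle Z,\mathcal LZ\rangle=0.\]

We have $T_{pN}=-wT_N$, and $T_N=\sum_{k^2\mid N}C_{N/k^2}$ for $p\nmid N$. So we can write
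\[\Theta=\sum_{p\nmid n}(\theta_nC_n+\theta'_nwC_n),\qquad\mathcal L=\sum_{p\nmid n}(\lambda_nC_n-\lambda'_nwC_n).\]
Because $p\alpha'>789$ and $p\alpha=p/20>2400$, the terms with $p\mid N$ are negligible. Precisely, with relative error below $10^{-100}$,
\begin{gather*}
\theta_n=\sum_{k\ge1}e^{-\alpha nk^2},\qquad\theta'_n=\frac{\alpha'}\alpha\sum_{k\ge1}e^{-\alpha'nk^2},\\
\lambda_n=\sum_{k\ge1}\frac{e^{-\alpha nk^2}}{nk^2},\qquad\lambda'_n=\sum_{k\ge1}\frac{e^{-\alpha'nk^2}}{nk^2}.
\end{gather*}
All these coefficients are therefore positive, and the errors are absorbed by the roundings below. For $a>0$ we have $\sum\sigma_1(N)e^{-aN}\le\zeta(2)/a^2$ and $\sum\sigma_1(N)e^{-aN}/N\le\zeta(2)/a$. Taking $a=\alpha-1/p$ and $a=\alpha'-1/p$ gives
\begin{equation}\label{mass}
\|\Theta\|\le1.003\Bigl(\frac{400\zeta(2)}p+\frac1{24}\Bigr)<0.0556,\qquad\Bigl\|\sum\lambda'_nwC_n\Bigr\|\le\frac{1.002}{480}<0.0021.
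\end{equation}
The first values are as follows, to four decimal places.
{\small\[
\begin{array}{c|ccccccccc}
n&1&2&3&4&5&6&7&8&9\\\hline
\theta_n&3.4633&2.3025&1.7882&1.4817&1.2725&1.1180&.9980&.9012&.8211\\
\lambda_n&1.2736&.5672&.3445&.2381&.1767&.1374&.1102&.0905&.0757
\end{array}
\]}

\medskip
\textbf{Step 2: a lower bound.} For $p\nmid N$, the divisor $T_N\cE_2$ contains $\cE_2$ at least as many times as there are ideals of norm $N$ in $\Z[i]$. The same holds for $\cE_3$ and $\Z[e^{2\pi i/3}]$. By Poisson summation, the sums $\sum_{\mathfrak a\ne0}e^{-a\,\mathrm{Norm}(\mathfrak a)}$ for these two rings are at least
\[\frac\pi{4a}-\frac14\qquad\text{and}\qquad\frac\pi{3\sqrt3\,a}-\frac16.\]
Both $\cE_i$ are $w$-invariant. So $\Theta\cE_2$ contains $31\cE_2$ and $\Theta\cE_3$ contains $23\cE_3$. In the identity $\langle x,\Theta\cE_i\rangle=0$, we bound the remaining terms by \eqref{pair}. This shows that $-31\langle x,\cE_2\rangle$ and $-23\langle x,\cE_3\rangle$ are both at most $2\cdot1.53\,\hh\,\|\Theta\|$. Proposition \ref{mumford} now gives
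\[\Ifin(x,\cE_2)\le0.0056\,\hh,\qquad\Ifin(x,\cE_3)\le0.0075\,\hh.\]
By Proposition \ref{self},
\begin{equation}\label{lower}
\langle x,x\rangle\ge\bigl(\tfrac16-0.0113-0.0003-0.0028-0.0050\bigr)\hh>0.147\,\hh.
\end{equation}

\medskip
\textbf{Step 3: an upper bound.} By Proposition \ref{distinct}, $x$ does not occur in $\Theta y$. From $\langle x,\Theta y\rangle=0$ and \eqref{pair} we get
\begin{equation}\label{cross}
-\langle x,y\rangle\le2.54\,\hh\,\|\Theta\|/\theta_1<0.0409\,\hh.
\end{equation}
Let $Q=(3+2C_2+C_4)(4+C_3)(20+C_5)$. The Hecke relations give
\[Q^2=(27+20C_2+11C_4+4C_8+C_{16})(20+8C_3+C_9)(406+40C_5+C_{25}).\]
Put $R=0.423\,Q^2/(27\cdot20\cdot406)=\sum r_nC_n$. Then $\langle Z,RZ\rangle\ge0$, since $Q$ is self-adjoint. The correspondence $R$ has degree less than $19$ and involves only $n\le3600$, so $\|R\|<0.0005$. We compare coefficients:
\[
\begin{array}{c|cccccc}
n&1&2&3&4&5&6\\\hline
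\lambda_n-\theta_n/9&.8888&.3114&.1458&.0734&.0354&.0131\\
r_n&.4230&.3133&.1692&.1723&.0417&.1253
\end{array}
\]
Also $\lambda_n<\theta_n/9$ for all $n\ge7$. For $n\le9$ this is read off from Step 1, and for $n\ge10$ it holds term by term. Therefore
\[\mathcal L-\tfrac19\Theta-R=b\,C_1-D,\]
where $b>0.465$ and $D$ has non-negative coefficients, with $d_1=0$. By \eqref{mass},
\[\|D\|\le0.0556/9+0.0021+0.0005<0.0088.\]
The operator on the left has non-positive quadratic form at $Z$, so $b\langle Z,Z\rangle\le\langle Z,DZ\rangle$. By Proposition \ref{distinct}, neither $x$ nor $y$ occurs in $DZ$. So \eqref{pair} gives
\[\langle Z,Z\rangle\le\frac{4\cdot2.54\cdot0.0088}{0.465}\,\hh<0.1923\,\hh.\]
Since $\langle y,y\rangle=\langle x,x\rangle$, this and \eqref{cross} yield
\begin{equation}\label{upper}
\langle x,x\rangle=\tfrac12\langle Z,Z\rangle-\langle x,y\rangle<0.138\,\hh.
\end{equation}

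\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Let $p\ge23$ with $p\ne37$, and suppose that $x^\tau\ne wx$. By Sections 2 and 3, the conditions \eqref{hyp} hold. They lead to both \eqref{lower} and \eqref{upper}, which is impossible. This proves the theorem. The corollary follows, because a reducible mod $p$ representation provides a $K$-rational subgroup of order $p$.
\end{proof}

\begin{remark}\label{sharp}
Every prime listed in Theorem \ref{main} occurs with $x^\tau\ne wx$. For $p\ne19$, take a non-CM elliptic curve over $\Q$ with a rational $p$-isogeny; then $x^\tau=x\ne wx$ over any $K$. The curve $X_0(19)$ is an elliptic curve with origin $\infty$, on which $z+wz$ is always the other cusp. It has rank $0$ over $\Q$ and rank $1$ over $\Q(\sqrt2)$ \cite[Section 5.2]{MJ}. So it has a point $x$ of infinite order over $\Q(\sqrt2)$ with $x^\tau=-x$, and then $x^\tau\ne wx$.
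\end{remark}

\end{document}
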